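\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\alg}{\overline{\mathbb{Q}}}
\newcommand{\CM}{\mathbb{Q}^{\mathrm{CM}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}
\newcommand{\GL}{\mathrm{GL}_2^+(\Q)}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Hilbert irreducibility at tuples of singular moduli}
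\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n \in \Z_{>0}$, let $k$ be a number field, and let $P \in k[X_1,\ldots,X_n,T]$ be irreducible over the field of modular functions of $n$ variables. We prove that $P(x_1,\ldots,x_n,T)$ is irreducible for all singular moduli $x_1,\ldots,x_n$ outside an effectively bounded finite union of proper special subvarieties, and that it stays irreducible after adjoining every class field of every imaginary quadratic field. As an application, the group generated by the differences of $n$ singular moduli is saturated in this field, up to roots of unity and an exponent depending only on $n$.
\end{abstract}

\maketitle

\section{Introduction}

Write $\h$ for the upper half plane and $j \colon \h \to \C$ for the modular invariant. A point $\tau \in \h$ is quadratic if $[\Q(\tau):\Q]=2$, and $x = j(\tau)$ is then called a singular modulus. Its discriminant $D(x)$ is that of the endomorphism ring of the lattice $\Z+\Z\tau$. A point of $\C^n$ is special if its coordinates are singular moduli. All singular moduli lie in the field $\CM$ generated by the maximal abelian extensions of all imaginary quadratic fields.

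The starting point of this paper is a theorem of Aslanyan, Eterovi\'c, and Fowler.

\begin{thm}[{\cite[Theorem~1.5]{AEF}}]\label{thm:AEF}
Let $n \in \Z_{>0}$. The tuples $(x_1,\ldots,x_n,y)$ of pairwise distinct singular moduli which satisfy a relation $\prod_i (x_i-y)^{a_i}=1$ with non-zero integers $a_i$ lie, with finitely many exceptions, on finitely many explicit special curves.
\end{thm}

Divide the exponents in such a relation by their greatest common divisor. The product becomes a root of unity, and hence a $p$th power in $\CM$ for every prime $p$. So the relation forces a polynomial $T^p - \prod_i (X_i-Y)^{a_i}$ to acquire a root in $\CM$ at a special point. We will determine, for an arbitrary polynomial, when this can happen. The theory of complex multiplication provides one mechanism.

\begin{definition}
A modular function of $n$ variables is a meromorphic function on $\h^n$ which is algebraic over $\Q(j(z_1),\ldots,j(z_n))$ and invariant under $\Gamma(N)^n$ for some principal congruence subgroup $\Gamma(N) \subset \SL$. These functions form a field $\M_n$, with $\M_0 = \alg$. We write $X=(X_1,\ldots,X_n)$ and identify $X_i$ with $j(z_i)$, so that $\alg(X) \subset \M_n$.
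\end{definition}

For each $f \in \M_n$ there is a number field $k$ such that the values of $f$ at quadratic points lie in $k\CM$. Our main theorem says that there is no other mechanism. Let $\Phi_N$ denote the $N$th modular polynomial.

\begin{definition}
A special point $x \in \C^n$ is $B$-generic if $\lvert D(x_i)\rvert > B$ for all $i$, and $\Phi_N(x_i,x_{i'}) \neq 0$ for all $i \neq i'$ and all $N \leq B$.
\end{definition}

\begin{thm}\label{thm:main}
Let $n \in \Z_{>0}$ and let $k$ be a number field. Suppose that $P \in k[X_1,\ldots,X_n,T]$ is irreducible in $\M_n[T]$. Then there is an effectively computable $B$ such that $P(x,T)$ is irreducible over $k\CM$ for every $B$-generic special point $x \in \C^n$.
\end{thm}

Nothing is assumed about the relative sizes of the discriminants or about the quadratic fields. For example, the $x_i$ may be Galois conjugates of one another. The proof also gives a converse, in several variables, to the main theorem of complex multiplication.

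\begin{thm}\label{thm:converse}
Let $k$ be a number field. Let $f$ be a meromorphic function on a connected open set $U \subset \h^n$ which is algebraic over $\Q(X)$ and is not the restriction of a modular function. Then there exists $B$ such that, if $\tau \in U$ and $j(\tau)$ is a $B$-generic special point, then $f$ is holomorphic at $\tau$ and $f(\tau) \notin k\CM$.
\end{thm}

Both theorems follow from a result which accounts for all special points and is uniform in $P$. To state it we need two more definitions.

\begin{definition}\label{def:special}
Let $s \geq 0$. A $j$-map on $\h^s$ is either a constant function whose value is a singular modulus $x$, or a function $z \mapsto j(gz_a)$ with $g$ a primitive integer matrix of positive determinant. Its level is $\lvert D(x) \rvert$ or $\det g$ respectively. A parametrisation is a tuple $\psi=(\psi_1,\ldots,\psi_n)$ of $j$-maps which includes $j(z_1),\ldots,j(z_s)$. The images $S = \psi(\h^s)$ are the special subvarieties of $\C^n$.

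The complexity $\Delta(S)$ is the least $B$ such that $S$ has a parametrisation with all levels $\leq B$. A polynomial $P(X,T)$, monic in $T$, has a modular root on $S$ if $P(\psi(z),f(z))=0$ for some parametrisation $\psi$ of $S$ and some $f \in \M_s$.
\end{definition}

Only finitely many special subvarieties have complexity below a given bound. For a special point, $\Delta(x) = \max_i \lvert D(x_i) \rvert$.

\begin{definition}
A Galois extension $\Omega$ of $\Q$ is $e$-abelian if $\Gal(\Omega/\Q)$ has a closed subgroup of index at most $e$ which commutes with all $e$th powers. The size of a polynomial $P$ over $\Z$ is $\max\{\deg P, \log \lVert P \rVert\}$, where $\lVert P \rVert$ is the sum of the absolute values of the coefficients.
\end{definition}

The maximal abelian extension of a Galois number field of degree $e$ is $e$-abelian. We will see that a root of $P(x,T)$ in $k\CM$ lies in an $e$-abelian field, with $e$ independent of $x$.

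\begin{thm}\label{thm:eff}
Let $n,e \in \Z_{>0}$. There is an effective constant $C=C(n,e)$ with the following property. Let $\Lambda \geq 3$ and let $P \in \Z[X_1,\ldots,X_n,T]$ be monic in $T$ and of size at most $\Lambda$. Let $x \in \C^n$ be a special point such that $P(x,T)$ has a root in an $e$-abelian field $\Omega$. Then $x$ lies on a special subvariety $S$ such that:
\begin{enumerate}
\item $\Delta(S) \leq \exp((\log \Lambda)^C)$;
\item $P$ has a modular root on $S$;
\item $P(x',T)$ has a root in $\Omega\CM$ for every special point $x' \in S$.
\end{enumerate}
\end{thm}

The uniformity allows us to return to Theorem~\ref{thm:AEF} and treat all exponents $p$ at once. Let $\mu_\infty$ be the group of roots of unity.

\begin{thm}\label{thm:kummer}
Let $u_1,\ldots,u_r \in \Z[X_1,\ldots,X_n]$ be non-zero. There exist a finite set $\mathcal{S}$ of special subvarieties and an integer $M \geq 1$ such that the following hold for every special point $x$ at which no $u_i$ vanishes.
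\begin{enumerate}
\item The point $x$ lies on some $S \in \mathcal{S}$ on which every multiplicative relation among $u_1(x),\ldots,u_r(x)$ holds identically.
\item Let $\Gamma_x$ be the group generated by $u_1(x),\ldots,u_r(x)$. If $\beta \in \CM$ has a positive power in $\Gamma_x$, then $\beta^M \in \Gamma_x \mu_\infty$.
\end{enumerate}
\end{thm}

When the $u_i$ are differences of coordinates, part (1) recovers Theorem~\ref{thm:AEF}; see Section~\ref{sec:ZP}. Part (2) has content even for a single difference.

\begin{cor}\label{cor:powers}
There are only finitely many pairs of distinct singular moduli $x,y \notin \{0,1728\}$ such that $x-y=\beta^m$ for some $\beta \in \CM$ and some $m \geq 2$.
\end{cor}

There is a similar consequence for Heegner points.

\begin{cor}\label{cor:heegner}
Let $E$ be an elliptic curve and $\pi \colon X_0(N) \to E$ a non-constant morphism, both defined over $\Q$. For every sufficiently large prime $p$ and every $n \in \Z_{>0}$, there exists $B$ with the following property. If $\tau \in \h^n$ and $j(\tau)$ is a $B$-generic special point, then $\pi(\tau_1),\ldots,\pi(\tau_n)$ are linearly independent in $E(\CM)/pE(\CM)$.
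\end{cor}

One ingredient of the proofs is a recent preprint: the theorem of OpenAI \cite{QRH} that Dirichlet $L$-functions have no zeros of real part greater than $7/8$. It is used only in Lemma~\ref{lem:analytic}, where any fixed zero-free half plane to the left of $1$ would serve equally well.

\subsection{Modular roots and exceptional subvarieties}

The hypothesis of Theorem~\ref{thm:main} is necessary. If $P$ factors over $\M_n$, then, after enlarging $k$, the polynomial $P(x,T)$ factors over $k\CM$ at every special point outside a hypersurface. The exceptional set may also have positive dimension.

\begin{example}
Weber's functions $j^{1/3}$ and $(j-1728)^{1/2}$ are modular, and their values at quadratic points lie in $\CM$. For instance, the singular modulus $x$ of discriminant $-163$ satisfies
\[ x = -640320^3, \qquad x-1728 = -163 \cdot 40133016^2. \]
The polynomial $T^2-(X_1-X_2)$ is irreducible over $\M_2$, since $j(z_1)-j(z_2)$ vanishes to order one along the diagonal. But it has a modular root on the special curve $X_2=1728$. Likewise, $T^3-(X_1-X_2)$ has a modular root on $X_2=0$. This explains the two excluded values in Corollary~\ref{cor:powers}.
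\end{example}

\subsection{Earlier work on irreducibility and special points}

The model for Theorem~\ref{thm:main} is the cyclotomic irreducibility theorem of Dvornicich and Zannier \cite{DZ}; see also \cite{Zannier}. There the special points are tuples of roots of unity, the field is $k\Q^{\mathrm{ab}}$, and the isogenies of $\mathbb{G}_{\mathrm m}^n$ take the place of modular covers. That proof rests on Loxton's theorem on sums of roots of unity, for which we know no modular substitute.

Theorem~\ref{thm:AEF} followed work of Pila and Tsimerman \cite{PT17} and of Fowler \cite{Fowler}. Pila and Tsimerman \cite{PT22} also proved the linear independence of Heegner points at generic tuples. Like Pila's proof of the Andr\'e--Oort conjecture for $\C^n$ \cite{Pila}, these arguments use o-minimality and concern exact relations. Indivisibility of Heegner points in a tower of ring class fields of one quadratic field occurs in Cornut's work \cite{Cornut}.

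Our method is different. Suppose that an algebraic function $f$ has an abelian value $y$ at a special point $x$, and let $\sigma$ be a Frobenius element at a small split prime $\ell$. The conjugates $\sigma^i y$ are the values at $x$ of Hecke translates of $f$. If $f$ is not modular, these translates generate an extension of $\M_n$ of exponentially growing degree. On the other hand, the $\sigma^i y$ are obtained from $(x,y)$ by iterating an $\ell$-adic analytic map. Since the Galois group is nearly abelian, the same map works at many places above $\ell$, and the product formula then permits only polynomial growth.

Several of these ideas have a history. Commutativity is used to spread a Frobenius congruence over many places by Amoroso and Dvornicich \cite{AD}. The analytic map lifts the Deligne--Tate map studied by Dwork \cite{Dwork}, and Frobenius lifts were applied to CM points by Buium and Poonen \cite{BP}. The determinant argument is of the kind used by Heath-Brown \cite{HB}. The idea that a single non-congruence function produces too many others comes from Calegari, Dimitrov, and Tang \cite{CDT}, whose theorem we also use. Proposition~\ref{prop:hyp} is Edixhoven's method \cite{Edixhoven}.

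\subsection{Structure of this paper}

Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:rigid} shows that $\M_n$ has no non-trivial finite extension stable under a Hecke translation. Section~\ref{sec:frob} contains the $\ell$-adic argument, which applies to sufficiently generic special points. Theorems~\ref{thm:eff}, \ref{thm:main}, and \ref{thm:converse} are deduced in Section~\ref{sec:pf}, and the applications in Section~\ref{sec:apps}. Section~\ref{sec:ZP} compares the results with the Zilber--Pink conjecture.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, $c$ denotes an effective positive constant which depends only on the number of variables and on $e$, and which may change at each occurrence. We write $h$ for the absolute logarithmic height and $G_\Q$ for $\Gal(\alg/\Q)$.

\subsection{Singular moduli}

A prime $\ell$ is split for a special point $x$ if the Kronecker symbol $(D(x_i)/\ell)$ equals $1$ for every $i$.

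\begin{thm}[{\cite[Theorem~1.1]{QRH}}]\label{thm:QRH}
No Dirichlet $L$-function has a zero of real part greater than $7/8$.
\end{thm}

\begin{lem}\label{lem:analytic}
\begin{enumerate}
\item Let $x \in \C^n$ be special and $B \geq \max\{3,\log\Delta(x)\}$. Then at least $B$ primes in $(B,B^c]$ are split for $x$.
\item A singular modulus $x$ of discriminant $D$ satisfies
\[ c^{-1}\lvert D\rvert^{1/3} \leq [\Q(x):\Q] \leq \lvert D\rvert, \qquad h(x) \leq c\log\lvert D\rvert. \]
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:QRH} and the explicit formula \cite[Chapter~12]{MV}, every character $\chi$ modulo $Q$ satisfies
\[ \sum_{p \leq Y} \chi(p)\log p = \delta_\chi Y + O\big(Y^{7/8}(\log QY)^2\big), \]
where $\delta_\chi$ is $1$ if $\chi$ is principal and $0$ otherwise. Take $Q=\prod_i \lvert D(x_i)\rvert$ and sum over the $2^n$ products of the characters $(D(x_i)/\cdot)$, each regarded modulo $Q$. Only the split primes contribute to the total, and the main terms add up to at least $Y$. Taking $Y=B^c$ gives (1).

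Write $D=f^2D_0$ with $D_0$ fundamental, and let $\chi=(D_0/\cdot)$. In the absence of an exceptional zero, $L(1,\chi) \gg 1/\log\lvert D_0\rvert$ and $(L'/L)(1,\chi) \ll \log\lvert D_0\rvert$ by \cite[Theorem~11.4]{MV}. The class number formula gives the lower bound for the degree, and counting reduced forms gives the upper bound. By the Chowla--Selberg formula, an elliptic curve with discriminant $D_0$ has stable Faltings height $\frac14\log\lvert D_0\rvert+\frac12(L'/L)(1,\chi)+O(1)$. An isogeny of degree $f$ changes this by at most $\frac12\log f$. The standard comparison of the Faltings height with $h(j)$ completes the proof; cf.~\cite{Habegger}.
\end{proof}

For each prime $\ell$, fix an embedding $\alg \to \C_\ell$, with $\lvert \ell\rvert_\ell=1/\ell$. Fix also $\sigma_\ell \in G_\Q$ which preserves $\lvert\cdot\rvert_\ell$ and induces the $\ell$th power map on the residue field.

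\begin{lem}\label{lem:CM}
Let $x$ be a singular modulus of discriminant $D$, let $\ell$ be split for $x$, and let $i \geq 1$.
\begin{enumerate}
\item The prime $\ell$ is unramified in $\Q(x)$, and $\Phi_{\ell^i}(x,\sigma_\ell^i x)=0$.
\item If $\lvert D\rvert>4\ell^{2i}$, then $\Phi_N(x,\sigma_\ell^i x) \neq 0$ for all $N<\ell^i$.
\item If $\lvert D\rvert>4\ell^2$, then $\lvert x^{\ell^2}-x\rvert_\ell=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $O$ be the order of discriminant $D$. Its ring class field is unramified at $\ell$, and $\sigma_\ell$ acts by $j(\mathfrak a) \mapsto j(\mathfrak l^{-1}\mathfrak a)$ for an ideal $\mathfrak l$ of norm $\ell$ \cite[\S11]{Cox}. Since $O/\mathfrak l^i$ is cyclic, (1) follows.

Every element of $O\setminus\Z$ has norm at least $\lvert D\rvert/4$. If (2) failed, we could compose the cyclic isogeny of degree $\ell^i$ with the dual of one of degree $N$. The result has degree less than $\lvert D\rvert/4$, so is an integer. The isogeny of degree $N$ would then be a rational, and hence integral, multiple of the cyclic one. This is impossible for $N<\ell^i$.

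By Deuring's theorem \cite[Chapter~13, Theorem~12]{Lang}, the reduction of $x$ is the $j$-invariant of an ordinary curve with endomorphism ring $O$. If it lay in $\mathbb F_{\ell^2}$, then Frobenius would be an element of $O\setminus\Z$ of norm $\ell^2$. This proves (3).
\end{proof}

\subsection{Modular functions}

Let $\mathcal F_N$ be the field of modular functions of one variable and level $N$ with Fourier coefficients in the $N$th cyclotomic field. It is a finite Galois extension of $\Q(j)$ \cite[\S6.2]{Shimura}. Let $\M_s(N)$ be the subfield of $\M_s$ fixed by $\Gamma(N)^s$. A single-valued algebraic function is rational, so $\M_s(1)=\alg(X)$. By Galois theory, $\M_s(N)$ is therefore generated by $\alg$ and $s$ copies of $\mathcal F_N$. It is the function field of $X(N)^s$ over $\alg$. We will use the following standard facts.

\begin{enumerate}
\item[(M1)] The fields $\M_s(N)$ and $\M_s$ are normal over $\Q(X)$. Each $g \in \GL^s$ gives an automorphism $g^* \colon f \mapsto f\circ g$ of $\M_s$.
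\item[(M2)] Every element of $\M_s$ is a quotient of holomorphic elements. Every holomorphic element is a $\alg$-linear combination of products $f_1(z_1)\cdots f_s(z_s)$, with the $f_a \in \mathcal F_N$ holomorphic on $\h$. The Fourier expansions of such $f_a$ have bounded denominators \cite[Theorem~3.52]{Shimura}.
\item[(M3)] If $f \in \mathcal F_N$ is finite at a quadratic point $\tau$, then $f(\tau) \in \Q(\tau)^{\mathrm{ab}}$ \cite[Theorem~6.31]{Shimura}.
\item[(M4)] A congruence subgroup has only finitely many characters whose kernel is a congruence subgroup, because open subgroups of $\mathrm{SL}_2(\widehat\Z)$ have finite abelianisation.
\end{enumerate}

We also need the unbounded denominators theorem, in its form over number fields. A pole at $\infty$ is removed by multiplying by a power of the discriminant form.

\begin{thm}[{\cite[Theorem~1.0.1 and the paragraph following it]{CDT}}]\label{thm:CDT}
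Let $f$ be holomorphic on $\h$, invariant under a subgroup of finite index in $\SL$, and meromorphic at the cusps. If the Fourier coefficients of $f$ at $\infty$ are integers of a number field, then $f$ is invariant under a congruence subgroup.
\end{thm}

\subsection{Special subvarieties}

A special subvariety can be detected by one special point of comparable complexity.

\begin{lem}\label{lem:test}
Let $S \subset \C^n$ be a special subvariety.
\begin{enumerate}
\item Let $B \geq \max\{3,\Delta(S)\}$. There is a special point $x \in S$ with $\Delta(x) \leq B^c$ such that every special subvariety of complexity at most $B$ which contains $x$ also contains $S$.
\item If $P$ has a modular root on a special subvariety $S' \supset S$, then it has one on $S$, with respect to any parametrisation.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi \colon \h^s \to S$ be a parametrisation with levels at most $B$. Choose distinct primes $p_1,\ldots,p_s \in (B^3,2^sB^3]$, and put $\tau_a=\sqrt{-p_a}$ and $x=\psi(\tau)$. Then $\Delta(x) \leq B^c$.

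Suppose that $x=\psi'(\tau')$, where $\psi'$ is a parametrisation on $\h^{s'}$ with levels at most $B$. For each $b \leq s'$, choose $i$ with $\psi'_i=j(z_b)$. If $\psi_i$ is constant, let $\lambda_b$ be the constant $\tau_b'$. If $\psi_i=j(gz_a)$, then $\tau'_b=\gamma g\tau_a$ for some $\gamma \in \SL$, and we let $\lambda_b(z)=\gamma gz_a$. This defines $\lambda \colon \h^s \to \h^{s'}$ with $\lambda(\tau)=\tau'$. We claim that $\psi=\psi'\circ\lambda$.

For each $i$, the $j$-maps $\psi_i$ and $\psi'_i\circ\lambda$ agree at $\tau$. If one of them is constant, its value belongs to a quadratic field of absolute discriminant at most $B$. If one of them depends on $z_a$, its value at $\tau$ belongs to the quadratic field $\Q(\sqrt{-p_a})$. So either both are constant, and hence equal, or they are $j(gz_a)$ and $j(g'z_a)$ for integer matrices with $\det g \leq B$ and $\det g' \leq B^2$. In the second case, $(\det g')g'^{-1}\gamma g$ fixes $\tau_a$ for some $\gamma \in \SL$. This is an integer matrix of determinant less than $p_a$, so it is scalar. The claim follows, and with it (1).

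For (2), take $B$ larger than the levels of two given parametrisations of $S$ and $S'$. A modular root $f$ on $S'$ is holomorphic, since $P$ is monic, and $f\circ\lambda$ is a modular root on $S$.
\end{proof}

\begin{prop}\label{prop:hyp}
Let $x \in \C^n$ be special and $B \geq \max\{3,\log\Delta(x)\}$. If a non-zero polynomial $F \in \Q[X]$ of degree at most $B$ vanishes at $x$, then $x$ is not $B^c$-generic.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being vacuous. We may assume that $F$ is irreducible over $\Q$ and involves $X_n$. Let $V$ be its zero set, and choose a split prime $\ell \in (B,B^c]$. Let $T_\ell$ be the Hecke correspondence on $\C^n$ given by $\Phi_\ell$ in every coordinate. Taking resultants with $\Phi_\ell$ in each variable, we see that $T_\ell V$ is the zero set of a non-zero $F_\ell \in \Q[X]$ of degree at most $B^c$. Since $\sigma_\ell x \in V$, Lemma~\ref{lem:CM}(1) gives $F_\ell(x)=0$.

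If $F$ does not divide $F_\ell$, then their resultant in $X_n$ is a non-zero polynomial of degree at most $B^c$ which vanishes at $(x_1,\ldots,x_{n-1})$. The induction hypothesis applies.

Otherwise $V \subset T_\ell V$. Every geometric component of $V$ has dimension $n-1$ and contains a special point, namely a conjugate of $x$. Also, $\ell$ exceeds $3$ and the degrees of the projections of these components to $n-1$ coordinates. Under these conditions, \cite[Theorem~4.1]{Edixhoven} states that the components of $V$ are special. So $F$ is, up to a scalar, either the minimal polynomial of some $x_i$ or some $\Phi_N(X_i,X_{i'})$. We conclude by Lemma~\ref{lem:analytic}(2) and the inequality $\deg\Phi_N \geq N$.
\end{proof}

\subsection{Abelian values}

For a special point $x=j(\tau) \in \C^n$, put $K_x=\Q(\tau_1,\ldots,\tau_n)$ and
\[ \Omega_x=\Q(\tau_1)^{\mathrm{ab}}\cdots\Q(\tau_n)^{\mathrm{ab}} \subset \CM. \]
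This field is abelian over $K_x$ and is $2^n$-abelian. It contains $\mu_\infty$ and all conjugates of the $x_i$. Note also that the compositum of an $e$-abelian and an $e'$-abelian field is $ee'$-abelian.

\begin{lem}\label{lem:abelian}
Let $x \in \C^n$ be special.
\begin{enumerate}
\item Let $k$ be a Galois number field of degree $\kappa$. If $y \in k\CM$ has degree at most $d$ over $\Q(x)$, then $y$ lies in a $(2^n\kappa\, d!)$-abelian field.
\item If $y \in \CM$ has a positive power in $\Q(x)$, then $y^{240} \in \Omega_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G=\Gal(k\CM/\Q)$. Let $H$ be the subgroup fixing $kK_x$, which has index at most $2^n\kappa$. The subgroup $A \subset H$ fixing $k$ and all imaginary quadratic fields is abelian and normal in $G$. Let $\sigma \in G$ and $\rho \in H$. Then $\alpha=\sigma^{2\kappa}$ and $\nu=\alpha^{-1}\rho^{-1}\alpha\rho$ lie in $A$, so
\[ \rho^{-1}\alpha^{d!}\rho=\alpha^{d!}\nu^{d!}. \]
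Being a commutator in $H$, the element $\nu$ fixes $\Omega_x$. Hence $\nu^{d!}$ fixes every conjugate of $y$. So $\rho$ commutes with $\sigma^{2\kappa d!}$ on the normal closure of $\Q(y)$, which proves (1).

For (2), take $k=\Q$ and assume $y \neq 0$. Let $\nu \in G$ fix $\Omega_x$, so that $\nu y=\zeta y$ with $\zeta \in \mu_\infty$. Let $\iota$ be complex conjugation, let $\sigma \in G$, and put $\theta=\sigma^2\iota\sigma^2\iota$. Then $\theta$ is central in $G$, as one checks in each $\Gal(K^{\mathrm{ab}}/\Q)$ with $K$ imaginary quadratic. It fixes all singular moduli, because ring class fields are generalised dihedral \cite[Lemma~9.3]{Cox}. So $\theta y/y$ is a root of unity and is fixed by $\nu$. The equation $\theta\nu y=\nu\theta y$ now gives $\zeta=\theta\zeta=\sigma^4\zeta$. Thus $\Gal(\Q(\zeta)/\Q)$ has exponent dividing $4$, and so $\zeta^{240}=1$.
\end{proof}

\section{Hecke-stable extensions of the modular function field}\label{sec:rigid}

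This section contains the functional part of the argument. Fix $s \geq 1$ and write $\M=\M_s$.

\begin{thm}\label{thm:rigid}
Let $q \geq 2$ be an integer, let $L$ be a finite extension of $\M$, and let $\phi$ be a field automorphism of $L$ with $\phi(\M)=\M$. Suppose that, for all $i \geq 0$ and $a \leq s$,
\[ \phi^i(X_a)=j(g_{i,a}z_a) \]
for a primitive integer matrix $g_{i,a}$ of determinant $q^i$. Then $L=\M$.
\end{thm}

We begin with a consequence of Theorem~\ref{thm:CDT}.

\begin{lem}\label{lem:mahler}
Let $v$ be holomorphic on $\h$, integral over $\Z[j]$, and invariant under a subgroup of finite index in $\SL$. Suppose that
\begin{equation}\label{eq:mahler}
b(z)v(z)=\sum_{i=0}^d b_i(z)v(Qz)^i
\end{equation}
for an integer $Q \geq 2$ and holomorphic $b,b_i \in \M_1$ with $b \neq 0$. Then $v \in \M_1$.
\end{lem}

\begin{proof}
Expand all the functions in $t=\exp(2\pi\sqrt{-1}z/N)$ for a suitable $N$. Choose $m$ so that $w=t^mv$ is a power series which is integral over $\Z[[t]]$. By Eisenstein's theorem, applied to $v$ as a Puiseux series in $1/j$, the coefficients of $w$ lie in a number field and $w$ has a positive radius of convergence under every embedding $\alg \to \C_p$.

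Fix such an embedding, and let $r$ be the minimum of $1$ and this radius. Let $r' \in p^{\Q}$ with $r'<r^{1/Q}$, and let $\mathcal T$ be the ring of power series over $\C_p$ converging on the closed disc of radius $r'$. By (M2) and \eqref{eq:mahler}, $w$ lies in the fraction field of $\mathcal T$. The ring $\mathcal T$ is a principal ideal domain containing $\Z[[t]]$, so $w \in \mathcal T$. Hence $r \geq r^{1/Q}$, that is, $r=1$.

The Gauss norm of any radius less than $1$ is multiplicative and is at most $1$ on $\Z[[t]]$. By integrality, it is at most $1$ on $w$. Letting the radius tend to $1$, we find that the coefficients of $w$ have absolute value at most $1$. They are therefore algebraic integers, and Theorem~\ref{thm:CDT} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Write $L=\M(w)$ with $w$ integral over $\Z[X]$. The minimal polynomial $F$ of $w$ over $\M$ has holomorphic coefficients, which lie in some $\M(N)$. Let $\Theta$ be the group of all $\gamma \in \GL^s$ such that $\gamma^*$ extends to an automorphism of $L$. Let $\Theta_a$ be its intersection with the $a$th factor.

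We first show that $\Theta$ is large. Put $g_i=(g_{i,1},\ldots,g_{i,s})$. The automorphism $(g_i^*)^{-1}\phi^i$ of $\M$ fixes $\Q(X)$, so it preserves $\M(N)$ by (M1). Hence $L$ is generated by $\phi^iw$, whose minimal polynomial has coefficients in $g_i^*\M(N)$. It follows that $g_{i,a}^{-1}\Gamma(N)g_{i,a} \subset \Theta_a$ for all $i \geq 0$. In particular, $\Gamma(N) \subset \Theta_a$.

Fix $a$ and write $g_{i,a}=\alpha_i d_i\alpha_i'$, with $\alpha_i,\alpha'_i \in \SL$ and $d_i=\mathrm{diag}(q^i,1)$. Infinitely many of the $\alpha'_i$ lie in one coset $\beta_a\Gamma(N)$. For these $i$ we have $d_i^{-1}\Gamma(N)d_i \subset \beta_a\Theta_a\beta_a^{-1}$. Let $\beta=(\beta_1,\ldots,\beta_s)$ and compose the inclusion $\M \to L$ with $\beta^*$. This replaces $\Theta$ by $\beta\Theta\beta^{-1}$ and does not change $X$, $\M(N)$, or $[L:\M]$. As $\phi$ will not be used again, we may assume that each $\Theta_a$ contains $\Gamma(N)$ and all translations by elements of $N\Z[1/q]$.

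Let $u>1$ be a power of $q$ with $u-1 \in N^2\Z[1/q]$, and put $\xi=(u-1)/(Nu)$. Then
\[
\begin{pmatrix}1&0\\Nu&1\end{pmatrix}
\begin{pmatrix}1&\xi\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-N&1\end{pmatrix}
\begin{pmatrix}1&-\xi u\\0&1\end{pmatrix}
=\begin{pmatrix}u^{-1}&0\\0&u\end{pmatrix}.
\]
So each $\Theta_a$ also contains the map $z \mapsto u^2z$.

Next we show that $L$ is unramified over $\h^s$. For $\gamma \in \Theta$, the polynomials $F$ and $\gamma^*F$ define the same extension of $\M$, so they split over the same fields. Hence the set of $z \in \h^s$ at which $F$ does not split over the field of meromorphic germs is stable under $\Theta$. The discriminant of $F$ vanishes on this set. If the set contained a point $z$, then the discriminant would vanish on $z+(N\Z[1/q])^s$, hence on $z+\R^s$, and hence identically. So $F$ splits near every point. Since $\h^s$ is simply connected and $F$ is monic, the roots of $F$ are holomorphic functions on $\h^s$.

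These roots are permuted by $\Gamma(N)^s$, so they are fixed by $\Gamma^s$ for some subgroup $\Gamma$ of finite index in $\SL$. The field $L'$ which they generate over $\M$ is stable under $\gamma^*$ for all $\gamma \in \Theta$. Write $L'=\M(v)$, where $v$ is a $\Z$-linear combination of the roots. With $z'=(z_2,\ldots,z_s)$, the function $v(u^2z_1,z')$ also generates $L'$. Therefore
\[ b(z)v(z)=\sum_i b_i(z)v(u^2z_1,z')^i \]
for some holomorphic $b,b_i \in \M$ with $b \neq 0$.

Let $z'$ have quadratic coordinates and be such that $b(\cdot,z') \neq 0$. Singular moduli are algebraic integers, so $v(\cdot,z')$ is integral over $\Z[j]$. By Lemma~\ref{lem:mahler}, its stabiliser is a congruence subgroup containing $\Gamma$. There are only finitely many such subgroups; let $\Gamma'$ be their intersection. The points $z'$ in question are dense in $\h^{s-1}$, so $v$ is invariant under $\Gamma'$ in the first variable. The same holds in the other variables. Thus $v \in \M$, and so $L=\M$.
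\end{proof}

\section{Frobenius lifts and generic special points}\label{sec:frob}

The aim of this section is to prove the following.

\begin{prop}\label{prop:generic}
Let $s,e \in \Z_{>0}$. There is an effective constant $C_0=C_0(s,e)$ with the following property. Let $\Lambda \geq 3$, and let $P \in \Z[X_1,\ldots,X_s,T]$ be squarefree, monic in $T$, and of size at most $\Lambda$. Let $x=j(\tau) \in \C^s$ be special, with $\log\Delta(x) \leq \Lambda$. Suppose that
\begin{equation}\label{eq:generic}
F(x) \neq 0 \text{ for all non-zero } F \in \Q[X] \text{ with } \deg F \leq \exp(C_0(\log\Lambda)^2).
\end{equation}
Let $f$ be a holomorphic germ at $\tau$ with $P(j(z),f(z))=0$. If $x_1,\ldots,x_s$ and $y=f(\tau)$ lie in an $e$-abelian field $\Omega$, then $f \in \M_s$.
\end{prop}

We keep this notation throughout the section. The constant $C_0$ is taken sufficiently large, and the constants $c$ do not depend on it.

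\subsection{An overconvergent Frobenius lift}

Let $\ell$ be a prime and $\mathcal O$ the valuation ring of $\C_\ell$. Write $P_T=\partial P/\partial T$ and
\[ J=P_T\prod_{a=1}^s(X_a^{\ell^2}-X_a). \]
Let $Y$ be the affine scheme with coordinates $W=(X,T,U)$ defined by $P=0$ and $UJ=1$. Powers of tuples are taken coordinatewise. For $r \geq 1$, let $\lVert\cdot\rVert_r$ be the Gauss norm on the Banach algebra of power series in $W$ over $\Q_\ell$ which converge on the closed polydisc of radius $r$. The norm of a tuple is the largest norm of an entry.

\begin{lem}\label{lem:lift}
There exist a positive integer $R \leq (\ell\Lambda)^c$ and an $(s+2)$-tuple $\Fr$ of power series over $\Z_\ell$, convergent on the polydisc of radius $r=\ell^{1/R}$, such that:
\begin{enumerate}
\item $\lVert\Fr-W^\ell\rVert_r<1$;
\item if $w,w' \in Y(\mathcal O)$ satisfy $\lvert w'-w^\ell\rvert_\ell<1$ and $\Phi_\ell(w_a,w'_a)=0$ for all $a \leq s$, then $w'=\Fr(w)$.
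\end{enumerate}
\end{lem}

\begin{proof}
Let $F(W,W')$ be the vector with entries
\[ \Phi_\ell(X_a,X_a'), \qquad P(X',T')-P(X,T)^\ell, \qquad U'J(X',T')-(UJ(X,T))^\ell. \]
Kronecker's congruence reads $\Phi_\ell(X_a,X_a') \equiv (X_a^\ell-X_a')(X_a-X_a'^\ell) \bmod \ell$. So we may write
\[ F(W,W^\ell+Z)=\ell F_0(W)+F_1(W)Z+F_2(W,Z), \]
where all coefficients are integers and $F_2$ has order at least $2$ in $Z$. The matrix $F_1$ is triangular. Modulo $\ell$, its diagonal entries are $X_a^{\ell^2}-X_a$, $P_T^\ell$, and $J^\ell$, so its determinant divides $J^{2\ell}$. Using the adjugate matrix, we find matrices $A,A_1$ over $\Z[W]$, of degree at most $(\ell\Lambda)^c$, with
\[ AF_1=(UJ)^{2\ell}\,\mathrm{Id}+\ell A_1. \]
Put $G(W,Z)=-\ell AF_0-\ell A_1Z-AF_2$. Choose $R$ so that $G$ has degree at most $R/3$ in $W$.

An integer polynomial of degree at most $R/3$ has norm $\lVert\cdot\rVert_r$ at most $\ell^{1/3}$. Hence $Z \mapsto G(W,Z)$ maps the ball $\lVert Z\rVert_r \leq \ell^{-2/3}$ to itself, with Lipschitz constant at most $\ell^{-1/3}$. Let $Z_0$ be its fixed point and put $\Fr=W^\ell+Z_0$. This gives (1).

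If $w,w'$ are as in (2), then $F(w,w')=0$ and $UJ=1$ at $w$. So $w'-w^\ell$ is a fixed point of $Z \mapsto G(w,Z)$, as is $Z_0(w)$. This map strictly decreases distances in the open unit polydisc, so the two points coincide.
\end{proof}

By (1), $\lVert\Fr\rVert_{r'} \leq r'^\ell$ for $1 \leq r' \leq r$. It follows that the iterates $\Fr^i$ have coefficients in $\Z_\ell$ and satisfy
\begin{equation}\label{eq:iterate}
\lVert\Fr^i\rVert_{r'} \leq r \quad \text{for } 1 \leq r' \leq r^{1/\ell^i}.
\end{equation}

\subsection{The choice of a prime}

Let $H \subset G_\Q$ be an open subgroup of index at most $e$ which commutes on $\Omega$ with all $e$th powers. Let $E$ be its fixed field, and give $H$ its Haar probability measure. For a non-zero algebraic integer $\alpha$, the product formula gives
\begin{equation}\label{eq:product}
\sum_\ell \int_H -\log\lvert\rho\alpha\rvert_\ell\,d\rho \leq e\,h(\alpha).
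\end{equation}
Indeed, the integrands are non-negative, so each average over $H$ is at most $e$ times the average over $G_\Q$.

By Lemma~\ref{lem:analytic}(2), $h(x_a) \leq c\Lambda$. The number $y$ is an algebraic integer, and $\lvert y\rvert \leq \lVert P\rVert\max_a\{1,\lvert x_a\rvert\}^\Lambda$ in every complex embedding. So $h(y) \leq c\Lambda^2$. The discriminant $\delta \in \Z[X]$ of $P$ with respect to $T$ is non-zero and has size at most $c\Lambda^2$. Hence $\delta(x) \neq 0$ by \eqref{eq:generic}, and $h(\delta(x)) \leq c\Lambda^3$.

If $\ell$ is split for $x$, then $\lvert\rho\delta(x)\rvert_\ell$ is either $1$ or at most $1/\ell$, by Lemma~\ref{lem:CM}(1). By \eqref{eq:product}, there are at most $c\Lambda^3$ split primes for which the second case has measure greater than $1/2$. So Lemma~\ref{lem:analytic}(1) provides a split prime $\ell \leq \Lambda^c$ such that $\lvert\rho\delta(x)\rvert_\ell=1$ for at least half of all $\rho \in H$. Fix this prime, and put
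\[ q=\ell^e, \qquad \sigma=\sigma_\ell^e. \]
By \eqref{eq:generic}, we have
\begin{equation}\label{eq:bigdisc}
\lvert D(x_a)\rvert \geq [\Q(x_a):\Q]>4q^4.
\end{equation}

Now $P_T(x,y)$ divides $\delta(x)$, and every conjugate of $x_a^{\ell^2}-x_a$ is an $\ell$-adic unit by Lemma~\ref{lem:CM}(3). Put $w=(x,y,J(x,y)^{-1}) \in Y(\Omega)$, and call $\rho \in H$ good if $\rho w \in Y(\mathcal O)$. At least half of $H$ is good. For good $\rho$, Lemmas~\ref{lem:CM}(1) and \ref{lem:lift}(2) give $\sigma_\ell^{i+1}\rho w=\Fr(\sigma_\ell^i\rho w)$ for all $i \geq 0$. Since $\rho$ and $\sigma$ commute on $\Omega$, we obtain
\begin{equation}\label{eq:commute}
\rho\sigma^iw=\Fr^{ei}(\rho w) \quad \text{for all good } \rho \text{ and all } i \geq 0.
\end{equation}
This is the only use of the hypothesis that $\Omega$ is $e$-abelian.

\subsection{An upper bound for the rank}

For $b,m \in \Z_{>0}$, let $V(b,m)$ be the $\Q$-vector space spanned by the monomials of degree at most $b$ in the numbers
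\[ \sigma^ix_1,\ldots,\sigma^ix_s,\sigma^iy \qquad (0 \leq i \leq m). \]

\begin{lem}\label{lem:upper}
We have $\dim V(b,m) \leq (bm\Lambda)^cq^{ms}$.
\end{lem}

\begin{proof}
We can choose $N \geq \dim V(b,m)/e$ of these monomials, say $\alpha_1,\ldots,\alpha_N$, which are linearly independent over $E$. There are then $\rho_1,\ldots,\rho_N \in H$ such that the algebraic integer
\[ \mathcal D=\det(\rho_\mu\alpha_\nu)_{\mu,\nu} \]
is non-zero. Since $N \leq (b+1)^{(s+1)(m+1)}$, bounding each row by its largest entry gives
\begin{equation}\label{eq:htdet}
h(\mathcal D) \leq N\log N+Nb(m+1)\Big(h(y)+\sum_a h(x_a)\Big) \leq cNbm\Lambda^2.
\end{equation}

Put $r'=r^{1/q^m}$. By \eqref{eq:iterate} and \eqref{eq:commute}, there are power series $g_\nu$ over $\Z_\ell$ with $\lVert g_\nu\rVert_{r'} \leq r^b$ such that $\rho\alpha_\nu=g_\nu(\rho w)$ for all good $\rho$. Let $t \in \Z_{>0}$ and $d=(b+Rt)q^m$. The coefficients of $g_\nu$ in degrees greater than $d$ have absolute value at most $r^br'^{-d}=\ell^{-t}$. So $g_\nu$ is congruent modulo $\ell^t$ to a polynomial over $\Z_\ell$ of degree at most $d$.

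On $Y$, multiplication by $J^d$ turns such a polynomial into a polynomial in $X,T$ of degree at most $2d\deg J$. The polynomials in $X,T$ of degree at most $d'$ span a space of dimension at most $(\deg P)(d'+1)^s$ modulo $P$. Hence the polynomials in $W$ of degree at most $d$ define a space of functions on $Y(\C_\ell)$ of dimension at most
\[ N_0=\Lambda(3d\deg J)^s. \]

For $\rho \in H$, let $N(\rho)$ be the number of $\mu$ such that $\rho\rho_\mu$ is good. The matrix $(\rho\rho_\mu\alpha_\nu)$ has entries in $\mathcal O$, and these $N(\rho)$ rows are congruent modulo $\ell^t$ to integral vectors spanning a space of dimension at most $N_0$. Expanding the determinant by multilinearity, we find
\[ -\log\lvert\rho\mathcal D\rvert_\ell \geq (N(\rho)-N_0)\,t\log\ell. \]
The average of $N(\rho)$ is at least $N/2$. So \eqref{eq:product} and \eqref{eq:htdet} give
\[ (N/2-N_0)\,t\log\ell \leq cNbm\Lambda^2. \]
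Take $t=\lceil 8cbm\Lambda^2\rceil$, with this value of $c$. Then $N \leq 4N_0$. Since $R$ and $\deg J$ are at most $\Lambda^c$, the lemma follows.
\end{proof}

\subsection{A lower bound for the rank}

We now realise $\sigma$ as an operation on functions. Write $\M=\M_s$. Let $\mathcal A$ be the ring of holomorphic germs at $\tau$ which are algebraic over $\Q(X)$. Its fraction field contains $\M$. By \eqref{eq:bigdisc}, no $x_a$ is $0$ or $1728$, so $X-x$ is a system of local coordinates at $\tau$. Algebraic power series converge, so $\mathcal A$ is the ring of those elements of $\alg[[X-x]]$ which are algebraic over $\Q(X)$.

By Lemma~\ref{lem:CM}(1), there is a tuple $g$ of primitive integer matrices of determinant $q$ such that $j(g\tau)=\sigma x$. Define
\[ \phi\Big(\sum_I c_I(X-x)^I\Big)=\sum_I \sigma(c_I)\,(j(gz)-\sigma x)^I. \]
This is the composite of two isomorphisms. The first applies $\sigma$ to the coefficients and the centre. It maps $\mathcal A$ onto the corresponding ring of germs at $g\tau$ and fixes $\Q[X]$. The second is $g^*$. So $\phi$ is an automorphism of $\mathcal A$ and of its fraction field. By (M1), $\phi(\M)=\M$. Moreover,
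\begin{equation}\label{eq:value}
(\phi v)(\tau)=\sigma(v(\tau)) \quad \text{for all } v \in \mathcal A.
\end{equation}

\begin{lem}\label{lem:geodesic}
For all $i \geq 0$ and $a \leq s$, we have $\phi^iX_a=j(g_{i,a}z_a)$ for a primitive integer matrix $g_{i,a}$ of determinant $q^i$.
\end{lem}

\begin{proof}
Applying powers of $\phi$ to $\Phi_q(X_a,\phi X_a)=0$ gives $\Phi_q(\phi^iX_a,\phi^{i+1}X_a)=0$. By induction, $\phi^iX_a=j(g_{i,a}z_a)$ for an integer matrix of determinant $q^i$. By \eqref{eq:value}, $j(g_{2,a}\tau_a)=\sigma^2x_a$. So $g_{2,a}$ is primitive, by \eqref{eq:bigdisc} and Lemma~\ref{lem:CM}(2). Therefore $\Phi_{q^2}(\phi^iX_a,\phi^{i+2}X_a)=0$ for $i=0$, and hence for all $i$.

The functions $j(\gamma z_a)$, with $\gamma$ an integer matrix whose determinant is a power of $\ell$, are the vertices of the $\ell$-isogeny tree. Two of them are at distance $d$ exactly when they are related by $\Phi_{\ell^d}$. In the sequence $(\phi^iX_a)_i$, neighbouring terms are at distance $e$, and terms two apart are at distance $2e$. So the path through them does not backtrack, and $\phi^iX_a$ is at distance $ie$ from $X_a$.
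\end{proof}

Let $L_m=\M(f,\phi f,\ldots,\phi^mf)$.

\begin{lem}\label{lem:lower}
Let $m \geq 1$ and $b=(m+1)(2sq+\lceil\Lambda\rceil)$. If $cm \leq C_0\log\Lambda$, then
\[ \dim V(b,m) \geq [L_m:\M]\,q^{ms}. \]
\end{lem}

\begin{proof}
Let $\mathcal K_0=\Q(X,\phi X,\ldots,\phi^mX)$ and $\mathcal K=\mathcal K_0(f,\phi f,\ldots,\phi^mf)$. By Lemma~\ref{lem:geodesic}, the orbit of the tuple $\phi^mX$ under $\SL^s$ has at least $q^{ms}$ elements. Since $\mathcal K_0 \subset \M$, we obtain
\[ [\mathcal K:\Q(X)]=[\mathcal K:\mathcal K_0][\mathcal K_0:\Q(X)] \geq [L_m:\M]\,q^{ms}. \]

The field $\mathcal K$ is built from $\Q(X)$ by successively adjoining roots of the monic polynomials $\Phi_q(\phi^iX_a,T)$ and $P(\phi^iX,T)$. Here $\Phi_q$ has degree at most $2q$ in each variable, and $\deg P \leq \Lambda$. So $[\mathcal K:\Q(X)] \leq \Lambda^{cm}$, and $\mathcal K$ has a basis over $\Q(X)$ consisting of monomials of degree at most $b$ in the $\phi^iX_a$ and $\phi^if$. By \eqref{eq:value}, their values at $\tau$ lie in $V(b,m)$. It suffices to show that these values are linearly independent over $\Q$.

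If they are not, then some non-zero $\Q$-linear combination $v$ of the basis elements vanishes at $\tau$. It is integral over $\Q[X]$, so the constant term of its minimal polynomial is a non-zero $F \in \Q[X]$ with $F(x)=0$. To bound $\deg F$, extend the valuation $-\deg$ from $\Q(X)$ to an algebraic closure. If the coefficients of a monic polynomial have degree at most $d$, then so do its roots. By induction, every conjugate of $\phi^iX_a$ has degree at most $(2q)^i$, and every conjugate of $\phi^if$ has degree at most $\Lambda(2q)^i$. Hence
\[ \deg F \leq [\mathcal K:\Q(X)]\,b\Lambda(2q)^m \leq \Lambda^{cm}, \]
which contradicts \eqref{eq:generic}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
The factors $q^{ms}$ in Lemmas~\ref{lem:upper} and \ref{lem:lower} cancel. Since $q \leq \Lambda^c$, we obtain
\[ [L_m:\M] \leq (m\Lambda)^{c_1} \quad \text{whenever } c_2m \leq C_0\log\Lambda, \]
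where $c_1,c_2$ depend only on $s$ and $e$. Choose $m \leq c\log\Lambda$ such that $2^m>(m\Lambda)^{c_1}$, and then take $C_0$ large enough for this $m$ to be allowed. The inclusions $L_0 \subset L_1 \subset \cdots \subset L_m$ cannot all be strict, so $L_{i+1}=L_i$ for some $i$. Then $\phi(L_i) \subset L_i$, and equality holds because both fields have the same degree over $\M$. By Lemma~\ref{lem:geodesic} and Theorem~\ref{thm:rigid}, $L_i=\M$. In particular, $f \in \M$.
\end{proof}

\section{The proofs of Theorems~\ref{thm:eff}, \ref{thm:main}, and \ref{thm:converse}}\label{sec:pf}

Let $P$ and $\Lambda$ be as in Theorem~\ref{thm:eff}. Say that a special subvariety $S$ lifts over a field $\Omega$ if $P$ has a modular root on $S$ and, for every special point $x' \in S$, the polynomial $P(x',T)$ has a root in $\Omega\Omega_{x'}$.

\subsection{Removing the genericity hypothesis}

We first allow the complexity of $S$ to depend weakly on $x$.

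\begin{prop}\label{prop:weak}
Let $x \in \C^n$ be special, with $\log\Delta(x) \leq \Lambda$. Suppose that $P(x,T)$ has a root $y$ in an $e$-abelian field $\Omega \supset \Omega_x$. Then $x$ lies on a special subvariety $S$ which lifts over $\Omega$ and satisfies $\Delta(S) \leq \exp((\log\Lambda)^c)$.
\end{prop}

\begin{proof}
Put $B_0=\Lambda$ and $B_{t+1}=\exp(\kappa(\log B_t)^2)$, where $\kappa=\kappa(n,e)$ is large. Consider the numbers $\lvert D(x_i)\rvert$ together with, for each pair $i<i'$, the least $N$ such that $\Phi_N(x_i,x_{i'})=0$, if there is one. There are at most $n^2$ of these numbers. So for some $t \leq n^2$, none of them lies in $(B_t,B_{t+1}]$. Put $B=B_t$, and note that $B \leq \exp((\log\Lambda)^c)$.

Choose a maximal set of coordinates of $x$ which form a $B$-generic point. After renumbering, this point is $x^\circ=(x_1,\ldots,x_s)=j(\tau)$. By maximality, there is a parametrisation $\psi$ on $\h^s$, with levels at most $B$, such that $\psi_a=j(z_a)$ for $a \leq s$ and $\psi(\tau)=x$. Let $S$ be its image. If $s=0$, then $S=\{x\}$ and we are done. So assume $s \geq 1$.

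We eliminate the variables $X_i$ with $i>s$ from $P$ by taking resultants. If $\psi_i$ is constant, we use the minimal polynomial of $x_i$. If $\psi_i=j(gz_a)$, we use $\Phi_{\det g}(X_i,X_a)$. These polynomials are monic in $X_i$ and have size at most $B^c$, by Lemma~\ref{lem:analytic}(2) and \cite{Cohen}. The result is a polynomial in $\Z[X_1,\ldots,X_s,T]$, monic in $T$ and of size at most $B^c$. Its squarefree part $P^\circ$ has the same properties, by Gelfond's lemma \cite[Lemma~1.6.11]{BG}. By construction, $P(\psi(z),T)$ divides a power of $P^\circ(j(z),T)$.

By the choice of $t$, the point $x^\circ$ is $B_{t+1}$-generic. So, by Proposition~\ref{prop:hyp}, no non-zero rational polynomial of degree at most $B_{t+1}^{1/c}$ vanishes at $x^\circ$. The constants $c$ in this paragraph and the previous one do not depend on $\kappa$. Hence, for $\kappa$ large, $P^\circ$ and $x^\circ$ satisfy the hypotheses of Proposition~\ref{prop:generic}, with $B^c$ in place of $\Lambda$. In particular, $P^\circ(x^\circ,T)$ has simple roots. So $P(\psi(z),T)$ splits over the holomorphic germs at $\tau$, and one of its roots $f$ satisfies $f(\tau)=y$. By Proposition~\ref{prop:generic}, $f \in \M_s$. Thus $P$ has a modular root on $S$.

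The function $f$ is holomorphic, so (M2) gives $f=\sum_\nu c_\nu f_\nu$, where $c_\nu \in \alg$ and each $f_\nu$ is a product of holomorphic elements of $\mathcal F_N$. Expand both sides in powers of $X-x^\circ$. The coefficients of $f$ lie in $\Omega$, because $y$ is a simple root of $P^\circ(x^\circ,T)$. Those of $f_\nu$ lie in $\Omega_x$ by (M3), because $\mathcal F_N$ is stable under $d/dj$. Applying an $\Omega$-linear projection $\alg \to \Omega$ to the coefficients, we may assume that all $c_\nu \in \Omega$. If $x'=\psi(\tau')$ is special, then $f(\tau') \in \Omega\Omega_{x'}$ by (M3). So $S$ lifts over $\Omega$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:eff}}

Every special point of the subvariety just found inherits the hypothesis on $x$. We may therefore apply Proposition~\ref{prop:weak} again, at a point of much smaller complexity.

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
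The subvariety $S_0=\{x\}$ lifts over $\Omega_0=\Omega$. Suppose that we have found a special subvariety $S_t \ni x$, of dimension at least $t$, which lifts over a $(2^{nt}e)$-abelian field $\Omega_t \subset \Omega\CM$.

Let $B=\max\{3,\Delta(S_t)\}$, and let $x' \in S_t$ be the point given by Lemma~\ref{lem:test}(1). Then $P(x',T)$ has a root in $\Omega_{t+1}=\Omega_t\Omega_{x'}$, which is $(2^{n(t+1)}e)$-abelian. Apply Proposition~\ref{prop:weak} to $x'$, with $\Lambda+c\log B$ in place of $\Lambda$. We obtain a special subvariety $S_{t+1} \ni x'$ which lifts over $\Omega_{t+1}$ and satisfies
\[ \log\Delta(S_{t+1}) \leq (\log(\Lambda+c\log B))^c. \]
Since $t \leq n$, the constants depend only on $n$ and $e$.

If $\Delta(S_{t+1}) \geq \Delta(S_t)$, then $\log B \leq (\log(\Lambda+c\log B))^c$. This implies $\log B \leq (\log\Lambda)^C$ for an effective $C=C(n,e)$, and we may take $S=S_t$.

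Otherwise, $\Delta(S_{t+1})<\Delta(S_t)$. Then $S_t \subset S_{t+1}$ by the choice of $x'$, and the inclusion is strict because the complexities differ. So $x \in S_{t+1}$ and $\dim S_{t+1} \geq t+1$, and we continue. This case can occur at most $n$ times.
\end{proof}

\subsection{Irreducibility}

\begin{prop}\label{prop:noroot}
Let $k$ be a number field and let $b \in \Z[X]$ be non-zero. Let $R \in \Z[X,T]$ be monic in $T$, with no root in $\M_n$. There is an effective $B$ such that, for every $B$-generic special point $x$, we have $b(x) \neq 0$ and $R(x,T)$ has no root in $k\CM$.
\end{prop}

\begin{proof}
We may assume that $k$ is Galois over $\Q$. The function $j-1$ has simple zeros, so
\[ P=R\cdot\big(T^2-b^2(X_1-1)\big) \]
has no root in $\M_n$. If the conclusion fails at a special point $x$, then $P(x,T)$ has a root in $k\CM$. By Lemma~\ref{lem:abelian}(1) and Theorem~\ref{thm:eff}, $x$ lies on a special subvariety $S$ on which $P$ has a modular root, with $\Delta(S) \leq B$ for an effective $B$ independent of $x$. Then $S \neq \C^n$, so no point of $S$ is $B$-generic.
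\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $y_1,\ldots,y_d$ be the roots of $P$ in an algebraic closure of $\M_n$. Choose a non-zero $b \in \Z[X]$ which is divisible in $k[X]$ by the leading coefficient of $P$, and such that the $by_i$ are integral over $\Z[X]$. For each non-empty proper subset $I \subset \{1,\ldots,d\}$, the polynomial $\prod_{i \in I}(T-by_i)$ has a coefficient $\theta_I \notin \M_n$. Let $R$ be the product of the minimal polynomials of the $\theta_I$ over $\Q(X)$. It lies in $\Z[X,T]$, and its size is effectively bounded in terms of $P$. By (M1), it has no root in $\M_n$.

Let $B$ be given by Proposition~\ref{prop:noroot}, and let $x$ be $B$-generic. Then $b(x) \neq 0$. Extend the specialisation $X \mapsto x$ from $k[X]$ to $k[X,by_1,\ldots,by_d]$. If $P(x,T)$ were reducible over $k\CM$, then some $\theta_I$ would specialise to an element of $k\CM$. This would be a root of $R(x,T)$, which is impossible.
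\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Choose a non-zero $b \in \Z[X]$ such that $bf$ is integral over $\Z[X]$, and hence holomorphic. By (M1), its minimal polynomial $R$ over $\Q(X)$ has no root in $\M_n$. Now apply Proposition~\ref{prop:noroot}.
\end{proof}

\section{Relations modulo powers}\label{sec:apps}

Fix $u_1,\ldots,u_r$ as in Theorem~\ref{thm:kummer}. In this section, constants may depend on these polynomials, and we do not keep track of effectivity. Write $u^\ba=\prod_i u_i^{a_i}$ for $\ba \in \Z^r$. Call a special point or subvariety admissible if no $u_i$ vanishes identically on it. For a subgroup $\Gamma \subset (\CM)^\times$, let $\Gamma'$ be the group of elements of $\CM$ with a positive power in $\Gamma$.

Amoroso and Zannier \cite{AZ} proved that, in an abelian extension of a number field of degree at most $d$, the non-zero values of $h$ are bounded below by a positive constant depending only on $d$. Applying this to $\Omega_x/K_x$ and using Lemma~\ref{lem:abelian}(2), we obtain, for every admissible special point $x$,
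\begin{equation}\label{eq:bogomolov}
h(\beta) \geq c^{-1} \quad \text{for all } \beta \in \Gamma_x'\setminus\mu_\infty.
\end{equation}

\subsection{A fixed exponent}

Let $S$ be an admissible special subvariety. Let $A_S$ be the lattice of those $\ba \in \Z^r$ for which $u^\ba$ is constant on $S$. It is saturated in $\Z^r$. Let $C_S$ be the group of these constants, so that $C_S \subset \Gamma_x$ for every admissible special point $x \in S$. The height defines a norm on $C_S\otimes\R$, and $C_S'/\mu_\infty$ is discrete in this space by \eqref{eq:bogomolov}. Hence $C_S\mu_\infty$ has finite index in $C_S'$.

\begin{lem}\label{lem:fixed}
There is an integer $M_S \geq 1$ with the following property. For each $m \geq 1$, there is a finite union $Z_m$ of proper special subvarieties of $S$ such that, if $x \in S\setminus Z_m$ is an admissible special point and $u^\ba(x) \in C_S'\cdot((\CM)^\times)^m$, then
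\[ M_S\ba \in m\Z^r+A_S. \]
\end{lem}

\begin{proof}
We may assume that $s=\dim S>0$ and $0 \leq a_i<m$. Choose a number field $k$ such that every element of $C_S'$ is an $m$th power in $k\CM$. Then $T^m-u^\ba(x)$ has a root in $k\CM$. By Lemma~\ref{lem:abelian}(1) and Theorem~\ref{thm:eff}, $x$ lies on a special subvariety $S'$, from a finite list depending on $S$ and $m$, on which $T^m-u^\ba$ has a modular root. Let $Z_m$ be the union of the $S\cap S'$, over those $S'$ in the list which do not contain $S$. Its components are special \cite[Lemma~3.3]{Edixhoven}.

Fix a parametrisation $\psi$ of $S$ and an integer $N$ with $u_i\circ\psi \in \M_s(N)$ for all $i$. If $x \notin Z_m$, then Lemma~\ref{lem:test}(2) gives $f \in \M_s$ with $f^m=u^\ba\circ\psi$. The map $\gamma \mapsto (f\circ\gamma)/f$ is a character of $\Gamma(N)^s$. By (M4), $f^{M_0} \in \M_s(N)$ for some $M_0$ depending only on $N$. On $X(N)^s$, we have
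\[ M_0\dv(u^\ba\circ\psi)=m\dv(f^{M_0}). \]
The homomorphism $\ba \mapsto \dv(u^\ba\circ\psi)$ has kernel $A_S$, and its image has finite index $M_1$ in its saturation in the group of divisors. We may take $M_S=M_0M_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kummer}(1)]
Let $S$ be admissible and let $m$ be a prime not dividing $M_S$. Let $x \in S\setminus Z_m$ be an admissible special point. The lattice $A=\{\ba : u^\ba(x) \in C_S'\}$ is saturated, and
\[ A_S \subset A \subset m\Z^r+A_S \]
by Lemma~\ref{lem:fixed}. So the free abelian group $A/A_S$ is $m$-divisible, and hence zero. Thus every relation $u^\ba(x)=1$ holds identically on $S$. Start with $S=\C^n$ and repeat the argument on the admissible components of $Z_m$. The dimension drops each time, so only finitely many subvarieties occur. These form $\mathcal S$.
\end{proof}

\subsection{Large exponents}

\begin{lem}\label{lem:large}
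There exists $p_0$ such that, for every admissible special point $x$, the group $\Gamma_x'/\Gamma_x\mu_\infty$ has no element of prime order $p>p_0$.
\end{lem}

\begin{proof}
Let $p>5$ be prime, and suppose that $u^\ba(x)$ is a $p$th power in $\CM$, where $0 \leq a_i<p$. It suffices to show that, if $p$ is large, then $\ba$ is congruent modulo $p$ to a multiple of some $\bb$ with $u^\bb(x) \in \mu_\infty$.

By Lemma~\ref{lem:abelian}(2), the $p$th roots of $u^\ba(x)$ lie in $\Omega_x$. The polynomial $T^p-u^\ba$ has size at most $cp$. So Theorem~\ref{thm:eff}, with $e=2^n$, gives a special subvariety $S \ni x$ with $\log\Delta(S) \leq (\log p)^c$, such that $u^\ba(x')$ is a $p$th power in $\CM$ at every special point $x' \in S$.

The hypersurface $u_1\cdots u_r=0$ has finitely many maximal special subvarieties \cite{Pila}. By Lemma~\ref{lem:test}(1), there is a special point $x' \in S$ with $\log\Delta(x') \leq (\log p)^c$ such that any of these subvarieties, or any member of $\mathcal S$, which contains $x'$ also contains $x$. Therefore $x'$ is admissible. Further, by Theorem~\ref{thm:kummer}(1), every multiplicative relation among the $u_i(x')$ also holds among the $u_i(x)$.

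By Dirichlet's approximation theorem, there exist $t \in \{1,\ldots,p-1\}$ and $\bb \equiv t\ba \bmod p$ with $\lvert b_i\rvert \leq cp^{1-1/r}$ for all $i$. Then $u^\bb(x')=\beta^p$ for some $\beta \in \Gamma'_{x'}$. By Lemma~\ref{lem:analytic}(2),
\[ h(\beta) \leq cp^{-1/r}(\log p)^c. \]
For large $p$, \eqref{eq:bogomolov} shows that $\beta$ is a root of unity. Then $u^\bb(x')$, and hence $u^\bb(x)$, is a root of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kummer}(2)]
Let $S$ be admissible and put $m=M_S\prod_{p \leq p_0}p$. Let $x \in S\setminus Z_m$ be an admissible special point, and consider the torsion group $Q=\Gamma_x'/\Gamma_xC_S'$.

Suppose that $\beta \in \Gamma'_x$ satisfies $\beta^m \in u^\ba(x)C_S'$. By Lemma~\ref{lem:fixed}, $M_S\ba \in m\bb+A_S$ for some $\bb \in \Z^r$, and so $\beta^{M_S} \in u^\bb(x)C_S'$. Thus every element of $Q$ killed by $m$ is killed by $M_S$. It follows that $M_S$ kills the $p$-primary part of $Q$ for every $p \leq p_0$. By Lemma~\ref{lem:large}, the other primary parts are trivial. So (2) holds at $x$ with exponent $M_S[C_S':C_S\mu_\infty]$. As in part (1), we finish by induction on the dimension, and take for $M$ the product of the finitely many exponents obtained.
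\end{proof}

\subsection{The two corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
We may assume that $m=p$ is prime. By Li's theorem \cite{Li}, $x-y$ is not a unit, so it is not a root of unity. Theorem~\ref{thm:kummer}(2), for $u_1=X_1-X_2$, then shows that $p$ divides $M$. By Lemma~\ref{lem:abelian}(1) and Theorem~\ref{thm:eff}, $(x,y)$ lies on one of finitely many special subvarieties $S$ on which $T^p-(X_1-X_2)$ has a modular root. We show that $S$ is a point.

The function $j(z_1)-j(z_2)$ has a zero of order one, and so does $j(z)-\alpha$ for $\alpha \notin \{0,1728\}$. This excludes $\C^2$ and the horizontal and vertical lines. The diagonal is excluded since $x \neq y$. The remaining special curves are parametrised by $(j(z),j(-1/(Nz)))$ with $N \geq 2$. At $z_0=\sqrt{-1/N}$, the difference of these two functions vanishes and has derivative $2j'(z_0)$. This is non-zero, since $j(z_0)>1728$. So the difference is not a $p$th power in $\M_1$.
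\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heegner}]
Write $E(\C)=\C/\mathcal L$, with Weierstrass function $\wp$ attached to a model over $\Q$. Lift $\pi$ to a holomorphic function $F \colon \h \to \C$. The homomorphism $\chi \colon \Gamma_0(N) \to \mathcal L$ given by $\chi(\gamma)=F\circ\gamma-F$ is non-zero, because $\pi$ is not constant. By (M4), if $p$ is large, then $\chi \bmod p\mathcal L$ does not vanish on any congruence subgroup.

For non-zero $\ba \in \{0,\ldots,p-1\}^n$ and $\omega \in \mathcal L/p\mathcal L$, put
\[ f_{\ba,\omega}(z)=\wp\Big(\frac{a_1F(z_1)+\cdots+a_nF(z_n)+\omega}{p}\Big). \]
This function is algebraic over $\Q(X)$. It is invariant under $\gamma \in \Gamma_0(N)$, acting on $z_i$, only if $a_i\chi(\gamma) \in p\mathcal L$. So it is not modular. If $\sum_i a_i\pi(\tau_i) \in pE(\CM)$, then some $f_{\ba,\omega}$ has at $\tau$ either a pole or a value in $\CM$. The result follows by applying Theorem~\ref{thm:converse} to these finitely many functions.
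\end{proof}

\section{The Zilber--Pink connection}\label{sec:ZP}

To recover Theorem~\ref{thm:AEF}, apply Theorem~\ref{thm:kummer}(1) in $\C^{n+1}$ with $u_i=X_i-X_{n+1}$. A tuple as in Theorem~\ref{thm:AEF} lies on some $S \in \mathcal S$ on which the coordinates are distinct functions and the given relation holds identically. By \cite[Theorem~1.4]{AEF}, there are only finitely many special curves with these two properties, and they are explicit. If $\dim S \geq 2$, then $S$ would contain infinitely many of them, since special curves are Zariski dense in $S$. So $S$ is a point or one of these curves.

Theorem~\ref{thm:kummer}(1) is a statement about atypical intersections in $\C^n\times(\C^\times)^r$, of the kind predicted by the Zilber--Pink conjecture; compare \cite[\S7]{AEF}. A proof of that conjecture for mixed Shimura varieties has recently been announced \cite{ZP}. It is not used here.

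Theorems~\ref{thm:main}, \ref{thm:eff}, and \ref{thm:kummer}(2) are of a different nature. If $x_1-x_2$ is a square in $\CM$, this does not place $(x_1,x_2,x_1-x_2)$ on any smaller special subvariety. What is exceptional is the field of definition of a point in a cover. We know of no way to deduce these theorems from the Zilber--Pink conjecture.

The same question may be asked for covers of any Shimura variety, and we leave it open. Our proof uses cusps, through Theorem~\ref{thm:CDT}, on every special subvariety of positive dimension. A Shimura variety with compact special curves would require a replacement for Theorem~\ref{thm:rigid}.

\begin{thebibliography}{99}

\bibitem{AD} F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem{AZ} F.~Amoroso and U.~Zannier, \emph{A uniform relative Dobrowolski's lower bound over abelian extensions}, Bull. Lond. Math. Soc. \textbf{42} (2010), 489--498.

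\bibitem{AEF} V.~Aslanyan, S.~Eterovi\'c, and G.~Fowler, \emph{Multiplicative relations among differences of singular moduli}, arXiv:2308.12244.

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BP} A.~Buium and B.~Poonen, \emph{Independence of points on elliptic curves arising from special points on modular and Shimura curves, II: local results}, Compos. Math. \textbf{145} (2009), 566--602.

\bibitem{CDT} F.~Calegari, V.~Dimitrov, and Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025); arXiv:2109.09040.

\bibitem{Cohen} P.~Cohen, \emph{On the coefficients of the transformation polynomials for the elliptic modular function}, Math. Proc. Cambridge Philos. Soc. \textbf{95} (1984), 389--402.

\bibitem{Cornut} C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002), 495--523.

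\bibitem{Cox} D.~A. Cox, \emph{Primes of the form $x^2+ny^2$}, Wiley, 1989.

\bibitem{DZ} R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. \textbf{139} (2007), 527--554.

\bibitem{Dwork} B.~Dwork, \emph{$p$-adic cycles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{37} (1969), 27--115.

\bibitem{Edixhoven} B.~Edixhoven, \emph{Special points on products of modular curves}, Duke Math. J. \textbf{126} (2005), 325--348; arXiv:math/0302138.

\bibitem{Fowler} G.~Fowler, \emph{Multiplicative independence of modular functions}, J. Th\'eor. Nombres Bordeaux \textbf{33} (2021), 459--509.

\bibitem{Habegger} P.~Habegger, \emph{Singular moduli that are algebraic units}, Algebra Number Theory \textbf{9} (2015), 1515--1524.

\bibitem{HB} D.~R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--595.

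\bibitem{Lang} S.~Lang, \emph{Elliptic functions}, second edition, Springer, 1987.

\bibitem{Li} Y.~Li, \emph{Singular units and isogenies between CM elliptic curves}, Compos. Math. \textbf{157} (2021), 1022--1035.

\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan, \emph{Multiplicative number theory I: classical theory}, Cambridge University Press, 2007.

\bibitem{QRH} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint with Lean formalisation, 30 September 2026, \url{https://github.com/openai/math}.

\bibitem{ZP} OpenAI, \emph{Effective Zilber--Pink for mixed Shimura varieties}, preprint, 11 December 2026, \url{https://github.com/openai/math}.

\bibitem{Pila} J.~Pila, \emph{O-minimality and the Andr\'e--Oort conjecture for $\C^n$}, Ann. of Math. (2) \textbf{173} (2011), 1779--1840.

\bibitem{PT17} J.~Pila and J.~Tsimerman, \emph{Multiplicative relations among singular moduli}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 1357--1382.

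\bibitem{PT22} J.~Pila and J.~Tsimerman, \emph{Independence of CM points in elliptic curves}, J. Eur. Math. Soc. \textbf{24} (2022), 3161--3182.

\bibitem{Shimura} G.~Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.

\bibitem{Zannier} U.~Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. \textbf{153} (2010), 397--425.

\end{thebibliography}

\end{document}
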